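\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pa}{\partial}
\newcommand{\n}{\mathbf{n}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Jbr}[1]{\langle #1\rangle}

\begin{document}
\title[Non-uniqueness for the Schamel equation]{On the non-uniqueness of finite energy solutions to the Schamel equation and lower power KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that uniqueness fails in the energy space $H^1(\R)$ for the initial value problem
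\[
\pa_tu+\pa_x^3u\pm|u|^\alpha\pa_xu=0,\qquad 0<\alpha\le 1/2 .
\]
The case $\alpha=1/2$ is the Schamel equation. For a set of smooth data which is dense in $H^{1/\alpha-1}(\R)$ we construct a continuum of global solutions, all of which conserve the mass and satisfy the energy inequality. There is no external force. The solutions differ by a signal which comes from $x=+\infty$ through an infinite chain of five-wave resonances.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with real solutions of the initial value problem (IVP)
\begin{equation}\label{gk}
\left\{\begin{aligned}
&\pa_tu+\pa_x^3u+\pa_xf(u)=0,\qquad x\in\R,\ t>0,\\
&u(0,x)=u_0(x),
\end{aligned}\right.
\qquad f(u)=\pm\frac{|u|^\alpha u}{1+\alpha},
\end{equation}
where $0<\alpha<1$. For $\alpha=1/2$ this is the model derived by Schamel \cite{Sch} for ion-acoustic waves in the presence of trapped electrons. Smooth solutions preserve the $L^2$ norm and the energy
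\[
E(u)=\int_\R\Big(\frac12(\pa_xu)^2\mp\frac{|u|^{\alpha+2}}{(\alpha+1)(\alpha+2)}\Big)dx .
\]
By a \emph{finite energy solution} we mean a distributional solution
\[
u\in C([0,\infty);L^2(\R))\cap L^\infty([0,\infty);H^1(\R))
\]
such that $\|u(t)\|_2=\|u_0\|_2$ and $E(u(t))\le E(u_0)$ for all $t\ge0$. A compactness argument provides one for each $u_0\in H^1(\R)$. The basic question is whether there is only one.

For the integer powers $u^k\pa_xu$, well-posedness in $H^1(\R)$ is due to Kenig, Ponce and Vega \cite{KPV}; see also Kato \cite{Ka}. When $\alpha<1$ the equation for the difference of two solutions contains the singular factor $|u|^{\alpha-1}$, and these methods do not apply. Cazenave and Naumkin \cite{CN} dealt with such a factor in the Schr\"odinger equation by keeping the solution above a negative power of $\Jbr{x}=(1+x^2)^{1/2}$. Linares, Miyazaki and Ponce \cite{LMP} proved in this way that \eqref{gk} is locally well-posed for data in a weighted subspace of $H^{2m+4}(\R)$ with $\inf\Jbr{x}^m|u_0|>0$, $m=[1/\alpha]+1$. The class was enlarged in \cite{FRRSY}. For the logarithmic KdV equation, Carles and Pelinovsky \cite{CP} constructed solutions in the energy space, and proved uniqueness when $\pa_x\log|u|$ is bounded.

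In the negative direction, Christ \cite{Ch} showed non-uniqueness for the periodic KdV equation in $H^s$, $s<0$, for an extended notion of solution. Convex integration was applied to periodic equations with integer powers in \cite{GMPR}. We know of no published result which decides uniqueness for \eqref{gk} in the energy space. We show that it fails.

\begin{theorem}\label{thm}
Let $0<\alpha\le1/2$ and $s=1/\alpha-1$, and fix either sign in \eqref{gk}. Given $\varphi\in C_c^\infty(\R)$ and $\delta>0$, there is $u_0\in H^s(\R)\cap C^\infty(\R)$ with
\[
\|u_0-\varphi\|_{H^s}<\delta,\qquad \inf_{x\in\R}\Jbr{x}^{1/(2\alpha)}(u_0-\varphi)(x)>0,
\]
for which \eqref{gk} has a family of finite energy solutions $u^\vartheta$, $\vartheta\in[0,2\pi)$. If $\vartheta\ne\vartheta'$, then $u^\vartheta(t)\neq u^{\vartheta'}(t)$ along a sequence of times $t\downarrow0$.
\end{theorem}

\begin{remark}
Since $s\ge1$, the data with infinitely many solutions are dense in $H^1(\R)$. They accumulate at zero and at every solitary wave. If $\varphi\ge0$, then $u_0$ is positive and satisfies the lower bound assumed in \cite{LMP}. Thus smoothness and a polynomial lower bound do not give uniqueness without further control at infinity.
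\end{remark}

\begin{remark}
On a background of height $\rho$, a wave train of frequency $K$ and amplitude comparable to $\rho$ can amplify perturbations at the rate $K\rho^\alpha$, and it travels at speed $3K^2$. If $K\sim\rho^{-\alpha}$ and the train has length $K^2$, its $H^s$ norm is of order $\rho K^{s+1}$. This is bounded exactly when $s\le1/\alpha-1$. The endpoint, which is needed for the Schamel equation, is reached by making the train logarithmically shorter.
\end{remark}

\begin{remark}
The range $1/2<\alpha<1$ is not covered. We do not claim that the solutions $u^\vartheta$ remain positive, or remain in $H^s(\R)$ when $s>1$.
\end{remark}

Let us describe the proof. The datum is a positive background, of size about $x^{-1/(2\alpha)}$, which carries wave trains near points $X_q\to\infty$. Near $X_q$ two \emph{pumps} amplify a pair of \emph{signals} through a five-wave resonance. One amplified signal travels to the left. Near $X_{q-1}$ it meets three \emph{converter} waves and generates the signal of the next amplifier, at a much lower frequency. The $q$-th step takes a time $O((\log X_q)^{-4})$. Hence a signal can come from infinity in an arbitrarily short time, with a phase $\vartheta$ which the datum does not determine.

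Several ingredients are classical. The polynomial lower bound, which makes $f$ smooth along our approximate solutions, is the device of \cite{CN,LMP}. The expansions are those of resonant geometric optics \cite{JMR}, carried far enough to beat a crude energy estimate, as in Grenier \cite{Gr}. That estimate combines Kato's weighted identity \cite{Ka} with the relative entropy method \cite{Da}. Instabilities at a sequence of scales produce non-uniqueness for forced fluid equations in \cite{Vi,ABC}, and transfers from high to low frequencies do so in \cite{Ch,CoPa}.

Section 2 contains three auxiliary lemmas. Theorem \ref{thm} is proved in Section 3.

\section{Preliminaries}

By homogeneity there is $C_0=C_0(\alpha)\ge1$ such that
\begin{equation}\label{taylor}
|f(V+w)-f(V)-f'(V)w|\le C_0V^{\alpha-1}w^2,\qquad V>0,\ w\in\R .
\end{equation}
We begin with a stability estimate in which only one of the two functions has to be positive.

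\begin{lemma}\label{stab}
Let $u$ be a finite energy solution starting at time $t_0$. Let $V\in C([t_0,1];H^1)$ be smooth and positive, with
\[
\pa_tV+\pa_x^3V+\pa_xf(V)=R_0+\pa_xR_1 .
\]
Let $\Phi$ be bounded, Lipschitz in $t$ and smooth in $x$, and assume
\[
\pa_x\Phi\ge\Jbr{x}^{-2},\qquad \max_{1\le j\le3}|\pa_x^j\Phi|\le M,\qquad \pa_t\Phi+C_0V^{\alpha-1}|\pa_xV|\le M .
\]
Then, with $C$ depending only on $M$ and $\sup(|u|+V)$,
\[
\sup_{[t_0,1]}\|e^\Phi(u-V)\|_2\le C\|e^\Phi(u-V)(t_0)\|_2+C\sup_{[t_0,1]}\|\Jbr{x}e^\Phi(|R_0|+|R_1|)\|_2 .
\]
\end{lemma}

\begin{proof}
Put $w=u-V$, $\phi=e^{2\Phi}$ and $r=f(u)-f(V)-f'(V)w$. Then
\begin{equation}\label{kato}
\begin{aligned}
\frac d{dt}\int\phi w^2={}&\int(\phi_t+\phi_{xxx})w^2-3\int\phi_xw_x^2+2\int\phi_x\int_0^wzf'(V+z)\,dz\\
&-2\int\phi V_xr-2\int\phi wR_0+2\int(\phi w)_xR_1 .
\end{aligned}
\end{equation}
Only one derivative of $w$ appears, and $f(u)-f(V)\in L^\infty H^1$, so the identity is justified by mollifying in $x$. By \eqref{taylor}, the terms containing $\phi_t$ and $r$ add up to at most $2M\int\phi w^2$. Since $\phi_x\ge2\Jbr{x}^{-2}\phi$,
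\[
2\int\phi|w_xR_1|\le\int\phi_xw_x^2+\int\Jbr{x}^2\phi R_1^2 .
\]
The other terms are estimated directly, and Gronwall's inequality applies.
\end{proof}

\begin{lemma}\label{comp}
Every $u_0\in H^1(\R)$ gives rise to a finite energy solution. If $u_n$ are finite energy solutions and $u_n(0)\to u_0$ in $H^1$, then a subsequence converges in $C([0,T];L^2)$, for every $T$, to a finite energy solution with datum $u_0$.
\end{lemma}

\begin{proof}
The mass and the energy bound $u_n$ in $L^\infty H^1$, and the equation bounds $\pa_tu_n$ in $L^\infty H^{-2}$. Identity \eqref{kato} with $V=0$, $R_0=R_1=0$ and a cut-off $\phi(x/R)$ shows that the mass in $|x|>2R$ is at most the initial mass in $|x|>R$ plus $CT/R$. The Arzel\`a--Ascoli theorem gives the convergence. The energy inequality follows by lower semicontinuity.

For existence, replace $f$ by $\pm(u^2+n^{-2})^{\alpha/2}u/(1+\alpha)$ and $u_0$ by $H^3$ approximations. For a smooth flux whose derivative grows at most linearly, $H^3$ data have global solutions which conserve mass and energy \cite{Ka}. The same compactness argument applies to them.
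\end{proof}

Next we choose the resonant frequencies. Set
\[
\eta_\pm(p)=\frac12\Big(2-p\pm\sqrt{\frac{p(4-2p-p^2)}{2-p}}\Big).
\]
Fix an algebraic number $P\in(1.17,1.18)$ of degree at least $200$. For $0<p<1/10$ let
\[
(\xi_1,\xi_2,\xi_3,\xi_4)=(1,p,\eta_+(p),\eta_-(p)),\qquad
(\xi_5,\xi_6,\xi_7)=\frac{\xi_3}P\,(1,\eta_+(P),\eta_-(P)).
\]
Then $\xi_{3},\xi_4=1\pm\sqrt{p/2}+O(p)$, and $0.08<\xi_7/\xi_3<\xi_6/\xi_3<\xi_5/\xi_3<0.86$.

\begin{lemma}\label{alg}
For $m=1$ and $m=3$,
\begin{equation}\label{res}
\xi_3^m+\xi_4^m=2\xi_1^m-\xi_2^m,\qquad \xi_3^m-2\xi_5^m+\xi_6^m+\xi_7^m=0 .
\end{equation}
Assume that $p$ is algebraic of degree $10$, and let $0\ne n=(n_1,n_2,n_3,n_5,n_6)\in\Z^5$. Then $\sum n_j\xi_j\ne0$. Moreover, $(\sum n_j\xi_j)^3=\sum n_j\xi_j^3$ only if $\pm n$ is a basis vector, or $(2,-1,-1,0,0)$, or $(0,0,-1,2,-1)$.
\end{lemma}

\begin{proof}
Let $Q(x,y,z)=(2x-y-z)^3-2x^3+y^3+z^3$. One computes
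\[
Q\big(1,y,\tfrac12(2-y+h)\big)=\tfrac34\big[(2-y)h^2-y(4-2y-y^2)\big].
\]
This gives \eqref{res}. It also shows that $Q$ is irreducible over $\mathbb C$.

By B\'ezout's theorem, a curve of degree at most $3$ which does not contain $\{Q=0\}$ meets it in at most nine points. If both curves are defined over a number field, these points have degree at most $9$ over that field. Now $p$ has degree $10$ over $\Q$, and $\xi_5$ has degree at least $10$ over $\mathbb F=\Q(p,\xi_3)$. Hence:
\begin{itemize}
\item a rational polynomial of degree $\le3$ vanishing at $(\xi_2,\xi_3)$ is a constant multiple of $Q(1,y,z)$;
\item a polynomial over $\mathbb F$ of degree $\le3$ vanishing at $(\xi_5,\xi_6)$ is a constant multiple of $Q(x,\xi_3,z)$.
\end{itemize}
The linear independence follows.

Suppose the cubic relation holds. Put $a=\sum_{j\le3}n_j\xi_j$ and $b=\sum_{j\le3}n_j\xi_j^3$. Then
\[
(a+n_5x+n_6z)^3-b-n_5x^3-n_6z^3=\lambda Q(x,\xi_3,z).
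\]
If $\lambda\ne0$, the coefficients of $x^2z$, $xz^2$ and $z^3$ give $(n_5,n_6)=\pm(2,-1)$, and that of $xz$ gives $a=\mp\xi_3$. If $\lambda=0$ and $(n_5,n_6)\ne0$, then $\pm(n_5,n_6)$ is a basis vector and $a=0$. If $n_5=n_6=0$, then
\[
(n_1x+n_2y+n_3z)^3-n_1x^3-n_2y^3-n_3z^3=\lambda'Q(x,y,z).
\]
For $\lambda'=0$, $\pm n$ is a basis vector. For $\lambda'\ne0$, the mixed terms show that $(n_1,n_2,n_3)$ is a multiple of $(2,-1,-1)$, and the coefficient of $y^3$ gives $n_2=\pm1$.
\end{proof}

\section{Proof of the main result}

\subsection{Parameters}
Let $\epsilon=1/100$. Let $\gamma\in(0,1)$ be the Fourier coefficient at $(2,-1)$ of $(1+2\epsilon\cos\theta_1+2\epsilon\cos\theta_2)^\alpha$. It is positive, because only odd powers in the binomial series contribute and $\binom\alpha n>0$ for odd $n$. Fix
\[
C_1=240\,C_0/(\alpha\gamma),\qquad A=10C_1,\qquad B=30/\alpha .
\]
The number $X_0$ will be taken large at the end. Put
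\[
X_q=X_0^{A^q},\qquad \ell_q=\log X_q\quad(q\ge-1),\qquad x_0=X_{-1}^{1/4}.
\]
Constants never depend on $q$ or $X_0$, and $o(1)$ refers to $X_0\to\infty$. We write $F\asymp H$ if the ratio is bounded above and below. We write $F\lessapprox H$ if $F\le C(\log x)^CH$, and $F\approx H$ if this holds in both directions. In statements about a fixed $q$, $\log x$ is replaced by $\ell_q$; the two will be comparable whenever both occur. The symbol $\D$ stands for any product of the operators $\pa_t$ and $x\pa_x$, and constants may depend on $\D$. Always $0\le t\le1$.

Choose a smooth background $\rho>0$ which is nonincreasing on $[0,\infty)$, constant on $[-1,x_0]$, and such that
\[
\rho^\alpha\asymp x^{-1/2}\log^3x,\quad |\D\rho|\le C\rho\quad(x\ge x_0),\qquad
\rho=\rho_q:=(X_q^{-1/2}\ell_q^3)^{1/\alpha}\ \text{ on }[20X_q,24X_q].
\]
For $x\le0$ let $\rho/\rho(0)$ be a fixed function, equal to $|x|^{-1/(2\alpha)}$ for $x\le-2$.

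At \emph{level} $q\ge0$ take $p=p_q=2^{1/10}/\lceil\ell_q^B\rceil$, with the corresponding $\xi_j$. Define $G_q$, $K_q$, $T_q$, $g_q$, $\Gamma_q$ by
\[
e^{G_q}=\frac{\rho_q^6}{\rho_{q+1}^{10}},\quad T_q=\frac{X_q}{3K_q^2},\quad \Gamma_q=K_q\rho_q^\alpha,\quad g_q=\gamma\Gamma_q\sqrt{\xi_3\xi_4},\quad g_qT_q=G_q .
\]
Then $\ell_{q+1}\le G_q\le5\ell_{q+1}/\alpha$, and
\[
K_q\asymp X_q^{1/2}\ell_q^2,\qquad T_q\asymp\ell_q^{-4},\qquad \Gamma_q\asymp\ell_q^5,\qquad T_{q+1}=(A^{-4}+o(1))T_q .
\]
Let $k_j^q=K_q\xi_j$ for $j\le5$. For $q\ge1$, by \eqref{res} and the implicit function theorem, there are $k_j^q=K_q\xi_j+O(K_{q-1})$, $j=6,7$, such that
\begin{equation}\label{link}
(k_3^q)^m-2(k_5^q)^m+(k_6^q)^m+(k_7^q)^m=(k_3^{q-1})^m,\qquad m=1,3 .
\end{equation}
We put $c_j=3k_j^2$, and omit the level when it is clear.

Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Set $\chi_q=\zeta(x/X_{q-1}^{1/2})$ and
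\begin{equation}\label{Phi}
\Phi(t,x)=\arctan x+C_0\sum_{q\ge0}\Gamma_q\,(24T_q-t)_+\,\zeta(x/X_q^{2/3}).
\end{equation}
The $q$-th summand, including the factor $C_0$, is at most $C_1\ell_{q+1}$. Therefore
\begin{equation}\label{Phib}
\Phi\le2+3AC_1\log x\quad(x\ge x_0),\qquad \Phi\le2+4C_1\log x\ \text{ on }\operatorname{supp}\chi_q' .
\end{equation}
A function is called \emph{negligible} if it equals $R_0+\pa_xR_1$ with $\Jbr{x}e^\Phi(|R_0|+|R_1|)$ bounded in $L^\infty([0,1];L^2)$.

\subsection{Modes and weights}
Let $\Lambda$ be the abelian group generated by symbols $e_1^q,\dots,e_4^q$ ($q\ge0$) and $e_5^q,e_6^q,e_7^q$ ($q\ge1$), with the relations
\[
e_3^q+e_4^q=2e_1^q-e_2^q,\qquad e_3^{q-1}=e_3^q-2e_5^q+e_6^q+e_7^q .
\]
Its elements are called \emph{modes}. The $\pm e_j^q$ are the \emph{letters} of level $q$. They are of three kinds: pumps ($j=1,2$), signals ($j=3,4$) and converters ($j=5,6,7$). The $e_j^q$ which are pumps or converters, together with any one $e_3^q$, form a basis of $\Lambda$.

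By \eqref{res} and \eqref{link} there are homomorphisms $\kappa,\omega:\Lambda\to\R$ with $\kappa_{e_j^q}=k_j^q$ and $\omega_{e_j^q}=(k_j^q)^3$. There is also a homomorphism $\deg:\Lambda\to\Z$ which vanishes on pumps and converters, with $\deg e_3^q=1$. Put
\[
\theta_\n=\kappa_\n x+\omega_\n t+\vartheta\deg\n,\qquad \Delta_\n=\kappa_\n^3-\omega_\n .
\]
The coefficients constructed below do not depend on $\vartheta$, and all bounds are uniform in $\vartheta$.

A \emph{word} for $\n$ is a finite list of letters with sum $\n$, and $|\n|$ is the least length of such a word. Let $\Lambda_q$ be the span of the letters of level $\le q$, and $\Lambda_{-1}=\{0\}$. A mode has \emph{level} $q$ if it lies in $\Lambda_q\setminus\Lambda_{q-1}$. It is then called \emph{short} if $|\n|\le\ell_q^2$. The zero mode is short too. A shortest word for a mode of level $q$ can be taken in $\Lambda_q$: use the projection which kills the pumps and converters of higher level and maps $e_3^j$ to $e_3^q$ for $j>q$. In particular $|\kappa_\n|\le CK_q|\n|$.

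To a letter $e$ of level $q$ we attach a weight $a_e(t,x)$. It vanishes for $x<X_{q-1}^{1/2}$, and otherwise it is given by
\begin{align*}
\text{pumps:}\quad &a_e=\tfrac12\rho_q\,\mathbf 1_{x\le24X_q},\qquad\qquad
\text{converters:}\quad a_e=\rho_q^2\,\mathbf 1_{x\le20X_q},\\
\text{signals:}\quad &a_e=\begin{cases}
\rho_q^2,&x\le20X_q,\\
\rho_{q+1}^{10}\rho_q^{-4}\exp\big(g_q\min\{(t-T_q)_+,T_q\}\big),&20X_q<x\le24X_q,\\
\rho_{q+1}^{10}\rho(x)^{-4},&24X_q<x\le20X_{q+1},\\
0,&x>20X_{q+1}.
\end{cases}
\end{align*}
Always $a_e\le\rho/2$. For signals and converters, $a_e\le\rho_q^2$ and $a_e\le x^{-1/2}\rho$. The weight of a word is $\rho\prod(a_e/\rho)$. For $x\ge x_0$ let $\sigma_\n$ be the supremum of the weights of the words for $\n$, the empty word included, and let $\sigma_\n=0$ for $x<x_0$. Thus, for $x\ge x_0$,
\begin{equation}\label{sig}
\sigma_0=\rho,\qquad \sigma_\n\sigma_\m\le\rho\,\sigma_{\n+\m},\qquad \sigma_\n\le2^{-|\n|}\rho,\qquad \sigma_\n\le\rho_q\ \text{ if $\n$ has level }q .
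\end{equation}

At a given $x$, only letters with $\ell_q\asymp\log x$ have nonzero weight. A nonzero sum of letters of levels $\ge j$ has level $\ge j-1$. Hence $\sigma_\n(t,x)\ne0$ implies $\ell_q\asymp\log x$, where $q$ is the level of $\n$, and the number of such short modes is $\lessapprox1$.

For a mode of level $q$ put $\beta_\n=\beta_q=1+K_q^2/x$, and put $\beta_0$ equal to $1$ when the index denotes the zero mode. Let $W_q=[X_q^{3/4},X_q^2]$. Since $\rho^\alpha\approx x^{-1/2}$,
\begin{equation}\label{beta}
K_q\rho^\alpha\lessapprox\beta_q,\qquad K_q\rho^\alpha\lessapprox x^{-1/6}\beta_q\ \text{ outside }W_q .
\end{equation}

\begin{lemma}\label{div}
There is $c\in(0,1/6]$ such that $|\Delta_\n|\ge x^c\beta_\n$ whenever $\n$ is short, $\n$ is neither zero nor a letter, and $\sigma_\n(t,x)\ne0$.
\end{lemma}

\begin{proof}
Let $\n$ have level $q$. Modulo $\Lambda_{q-1}$ it equals $\sum n_je_j^q$, $j\in\{1,2,3,5,6\}$, with $0\ne n=O(|\n|)$. Put $\bar\kappa=\sum n_j\xi_j$ and $\bar\omega=\sum n_j\xi_j^3$. Then
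\[
\kappa_\n=K_q\bar\kappa+O(|\n|K_{q-1}),\qquad \omega_\n=K_q^3\bar\omega+O(|\n|K_q^2K_{q-1}),
\]
with no error terms if $q=0$. The numbers $\bar\kappa$ and $\bar\kappa^3-\bar\omega$ are algebraic, of bounded degree and of height at most $(\ell_q|\n|)^C$. By Liouville's inequality, each is zero or at least $(\ell_q|\n|)^{-C}$ in modulus. By Lemma \ref{alg}, $|\kappa_\n|\approx K_q$, and $|\Delta_\n|\approx K_q^3$ unless $\n=e+\m$ with $e$ a letter of level $q$ and $\m\in\Lambda_{q-1}$.

In the latter case $\m\ne0$ has a level $i<q$ with $\ell_i\asymp\log x$. The same argument gives $|\kappa_\m|\approx K_i$. Hence
\[
|\Delta_\n|=|3\kappa_e^2\kappa_\m+3\kappa_e\kappa_\m^2+\Delta_\m|\approx K_q^2K_i .
\]
In both cases $|\Delta_\n|/\beta_q$ exceeds a fixed positive power of $x$.
\end{proof}

This $c$ is fixed from now on. The next lemma identifies the interactions that matter.

\begin{lemma}\label{words}
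Let $e$ be a letter of level $q$. Then $\sigma_e=a_e$. For $x\in W_q$, a word for $e$ has weight at most $x^{-1/2}a_e$, unless the list obtained by deleting its pumps of level $q$ is
\begin{itemize}
\item[(I)] empty, and $e$ is a pump; or
\item[(II)] a single letter of the same level and kind as $e$, and $e$ is not a pump; or
\item[(III)] $\pm(e_3^{q+1},-e_5^{q+1},-e_5^{q+1},e_6^{q+1},e_7^{q+1})$, and $e$ is a signal.
\end{itemize}
\end{lemma}

\begin{proof}
Take a word for $e$. Let $M_j$ be the total degree of its letters of level $\ge j$, minus $\deg e$ if $j\le q$. Comparing coordinates, its converters of level $j$ add up to $M_j(-2e_5^j+e_6^j+e_7^j)$, plus $e$ if $e$ is a converter of level $j$. Likewise, its pumps of level $q$ add up to a multiple of $2e_1^q-e_2^q$, plus $e$ if $e$ is a pump. So if $e$ is a pump or a converter, the word contains a letter of the same level and kind. Its weight is then at most $a_e$. The same bound holds if $e$ is a signal and the word contains a signal of level $q$.

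If $e$ is a signal and the word contains no signal of level $q$, then $M_q\ne M_{q+1}$. If $M_q\ne0$, there are four converters of level $q$, and the weight is at most $x^{-3/2}a_e$. Otherwise there are four converters of level $q+1$ and a signal of level $\ge q+1$. The weight is then at most $\rho_{q+1}^{10}\rho^{-4}\mathbf 1_{X_q^{1/2}\le x\le20X_{q+1}}\le a_e$. This proves $\sigma_e=a_e$.

In $W_q$, every letter other than a pump of level $q$ has $a/\rho\le x^{-1/2}$. So any such letter in addition to those just found gains a factor $x^{-1/2}$. Finally, in the last case with no additional letter, the signal must be $\pm e_3^{q+1}$, since the pump coordinates of $e_4^{q+1}$ could not cancel.
\end{proof}

For $d\ge0$, let $\cS^d$ be the class of sums $\sum w_\n(t,x)e^{i\theta_\n}$ over short modes, with smooth coefficients and $w_{-\n}=\overline{w_\n}$, such that:
\begin{itemize}
\item[(a)] $|\D w_\n|\lessapprox x^{-d}\sigma_\n$;
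\item[(b)] $w_\n$ vanishes to infinite order at $t=0$ for all $x$ if $\deg\n\ne0$, and for $x\le X_q/10$ if $\n$ has level $q$.
\end{itemize}
Let $\cR^d$ be defined in the same way, with $\beta_\n\sigma_\n$ in place of $\sigma_\n$. We say that its elements have \emph{order} $d$. Products of such sums are formal products indexed by $\Lambda$. They preserve (b), and by \eqref{sig} the short part of $\cS^d\cdot\cS^{d'}/\rho$ lies in $\cS^{d+d'}$.

\subsection{The pumps and the linearized envelope equations}
Fix $q$. Let $0\le\psi\le1$ be smooth, equal to $1$ on $[-20,20]$ and supported in $[-21,21]$. Set $\psi_1(z)=\psi((z-23X)/(\sqrt pX))$. Let $0\le\psi_2\le1$ be equal to $1$ on $[21X,22X]$ and supported within $\sqrt pX$ of this interval, with $|\psi_2^{(j)}|\le C_j(\sqrt pX)^{-j}$. Define
\[
V_q=\rho+2\operatorname{Re}\big(A_1e^{i\theta_{e_1}}+A_2e^{i\theta_{e_2}}\big),\qquad
A_j=\epsilon\rho_q\,\chi_q(x)\,\psi_j(x+c_jt)\,e^{i\phi_j}.
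\]
The first pump is a short fast pulse. The second is a long train which hardly moves. The coefficient of $f(V_q)$ at $e_j$ has the form $N_jA_j$, where $N_j$ is a real function of $|A_1|^2$, $|A_2|^2$ and $\rho$. We define the real phases by
\begin{equation}\label{phase}
(\pa_t-c_j\pa_x)\phi_j=-k_jN_j,\qquad \phi_1(0,x)=0,\quad \phi_2(0,x)=\nu x .
\end{equation}
The number $\nu=O(\Gamma/K^2)$ is chosen in Lemma \ref{gain}.

Along a characteristic $x+c_jt=\text{const}$ in $x\ge x_0$ one has
\begin{equation}\label{int}
\int\beta_q\,dt\lessapprox1 ,
\end{equation}
because $c_j\approx K^2$. Differentiate \eqref{phase} in $t$, integrate along the characteristics which start in the support of $\psi_j$, and recover $x\pa_x$ from the equation. Using \eqref{beta} and \eqref{int}, we get $|\D A_j|\lessapprox a_{e_j}$.

For a sum $Z$ over the letters of level $q$, put
\[
(\T_qZ)_e=(\pa_t-3\kappa_e^2\pa_x)Z_e+i\kappa_e\big(f'(V_q)Z\big)_e .
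\]
Let $h_0$ and $h_*$ be the coefficients of $f'(V_q)$ at $0$ and at $2e_1-e_2$. Then $h_0$ is real. Also, $h_*$ is $\pm A_1^2\overline{A_2}\rho^{\alpha-3}$ times a power series in $|A_j|^2/\rho^2$ with positive coefficients. The operator $\T_q$ splits according to the kind of the letters. Writing $Z_j=Z_{e_j}$, for a converter it is $\pa_t-c_j\pa_x+ik_jh_0$, and for the signals it is
\begin{equation}\label{pair}
\begin{aligned}
&(\pa_t-c_3\pa_x+ik_3h_0)Z_3+ik_3h_*\overline{Z_4},\\
&(\pa_t-c_4\pa_x+ik_4h_0)Z_4+ik_4h_*\overline{Z_3}.
\end{aligned}
\end{equation}
With $\tau=30\sqrt p\,T$, we have
\begin{equation}\label{coup}
\sqrt{k_3k_4}\,|h_*|\le g\,\mathbf 1_{T-\tau\le t\le2T+\tau}\,\mathbf 1_{20X<x<24X},\qquad \Gamma\tau=O(\ell^{1-B/2}).
\end{equation}

\begin{lemma}\label{lin}
Let $d,y\ge0$ and $\mu=\max\{x,y\}^{-d}$. Let $F$ be a sum over the letters of level $q$ which satisfies \emph{(b)} and $|\D F_e|\lessapprox\beta_q\mu a_e$. Then the solution of $\T_qZ=F$, $Z|_{t=0}=0$, satisfies \emph{(b)} and $|\D Z_e|\lessapprox\mu a_e$ for $x\ge X_{q-1}^{1/2}$. Moreover $\T_q(\chi_qZ)-F$ is negligible, also after summation over $q$.
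\end{lemma}

\begin{proof}
We first bound $Z$ itself, allowing initial values $\lessapprox\mu a_e$. The function $\mu a_e$ increases along the characteristics, up to a factor $\approx1$. For signals in $x>24X$ this holds because a characteristic moves by at most $4K^2\lessapprox X$. Since $h_0$ is real, \eqref{int} gives the bound for converters.

For pumps, $\T_q$ is the linearization of $(\pa_t-c_j\pa_x)A_j+ik_jN_jA_j$. With $Z_j=e^{i\phi_j}z_j$ the equations become
\[
(\pa_t-c_j\pa_x)z_j=e^{-i\phi_j}F_j-2ik_j|A_j|\sum_{l=1,2}\frac{\pa N_j}{\pa|A_l|^2}\,|A_l|\operatorname{Re}z_l .
\]
The last term is purely imaginary, and its coefficients are $\lessapprox\beta_q$. So we bound first $\operatorname{Re}z_j$ and then $\operatorname{Im}z_j$.

The signals are decoupled outside $I=(20X,24X]$. Let $m(t)=\max_{j=3,4}\sup_I|Z_j|/\sqrt{k_j}$, and let $a(t)$ be the signal weight on $I$. By \eqref{pair} and \eqref{coup},
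\[
m(t)\le C\ell^CK^{-1/2}\mu(20X)\,a(t)+g\int_0^t\mathbf 1_{[T-\tau,2T+\tau]}(t')\,m(t')\,dt'.
\]
The weight $a(t)$ grows at exactly the rate $g$ on $[T,2T]$, and $g\tau=o(1)$. So Gronwall's inequality loses only a factor $C(1+G)$. This gives the bound on $I$, and it propagates to the left.

The commutators of $\T_q$ with $\pa_t^i$ are admissible sources, by \eqref{beta}. The initial values of $\pa_t^iZ$ are computed from the equation. They vanish where (b) requires it, and elsewhere $\beta_q\lessapprox1$. Thus $|\pa_t^iZ_e|\lessapprox\mu a_e$ by induction. For $x\le X$ the equation then gives the derivatives $x\pa_x$, since $x\beta_q/c_j\lessapprox1$. For $x\ge X$ we commute with $\pa_x^j$, using the factor $x^{-j}\mu$ in place of $\mu$, and recover the time derivatives from the equation.

Finally, $\T_q(\chi_qZ)-F$ consists of terms $He^{i\theta_e}$ supported in $[X_{q-1}^{1/2},2X_{q-1}^{1/2}]$, with $|\D H|\lessapprox K_q^2\rho_q$. Write
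\[
He^{i\theta_e}=\pa_x\big(He^{i\theta_e}/i\kappa_e\big)-(\pa_xH)e^{i\theta_e}/i\kappa_e .
\]
Since $\alpha\le1/2$, we have $K_q\rho_q\lessapprox X_q^{-1/2}\asymp x^{-A}$ on this interval. By \eqref{Phib} and $A=10C_1$, the term is negligible.
\end{proof}

For the same reason, the terms containing $\chi_q'$ in $(\pa_t-c_j\pa_x)A_j+ik_jN_jA_j$ are negligible. There are no other terms, by \eqref{phase}.

\subsection{The signals and the converters}
Let $t_q$ be the time at which the $e_3^q$-characteristic through $(5T_q/2,\,20.5X_q)$ meets the line $x=X_{q-1}$. Then $t_q=(23+o(1))T_q$, so $t_{q+1}<T_q/2$. Put $w_q=p_qT_q$ and
\[
\mathcal P_q(t)=\rho_{q+1}^{10}\,\psi\big((t-t_{q+1})/w_{q+1}\big).
\]
Let $\varpi_q$ be a smooth cut-off, equal to $1$ on $W_q$ and supported in $[X_q^{3/4}/2,2X_q^2]$, with $|\D\varpi_q|\le C$. We define the signals of level $q$ as the solution, vanishing at $t=0$, of
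\begin{equation}\label{seed}
(\T_qZ)_e=-\tfrac i2\kappa_e\,\varpi_q\,\big(f^{(5)}(V_q)\big)_{e-e_3}\,\mathcal P_q(t),\qquad e=e_3,\,-e_4 .
\end{equation}
Lemma \ref{lin} applies with $d=0$. Note that this definition does not involve the waves of other levels.

\begin{lemma}\label{gain}
For a suitable $\nu$, one has $|Z_3|\approx\rho_q^2$ for $t\ge5T/2$ on the $e_3$-characteristics through
\[
\Sigma_q=\{t=5T/2,\ |x-20.5X|\le10\sqrt pX\}.
\]
\end{lemma}

\begin{proof}
Since $|c_j-c_1|\cdot5T/2\le4\sqrt pX$ for $j=3,4$, the domain of dependence of $\Sigma_q$ for \eqref{pair} lies in the strip $|x+c_1t-23X|\le14\sqrt pX$. There $\rho=\rho_q$ and $|A_1|=\epsilon\rho_q$. Moreover, $A_2=0$ for $t\notin[T-\tau,2T+\tau]$, and $|A_2|=\epsilon\rho_q$ for $t\in[T+\tau,2T-\tau]$.

For $t\le T-\tau$ we therefore have $Z_4=0$, and $Z_3$ depends only on $t$. The function $f^{(5)}$ has constant sign on $(0,\infty)$, and $\Gamma w_{q+1}=o(1)$. So, once the source has acted,
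\[
|Z_3|=D\asymp\Gamma w_{q+1}\,\rho_{q+1}^{10}\rho_q^{-4}.
\]
On each of the two transition intervals of length $2\tau$, the pair $(Z_3,Z_4)$ changes by a relative amount $O(\Gamma\tau)$ along the characteristics, and $\phi_1$ changes by $O(\Gamma\tau)$.

On $[T+\tau,2T-\tau]$ the quantities $h_0$ and $N_1$ are constant, and
\[
h_*=\pm\gamma\rho_q^\alpha\,e^{i(\Psi+O(\Gamma\tau))},\qquad \Psi=\text{const}-2k_1N_1t-\nu(x+c_2t).
\]
Here we used that $\phi_2-\nu(x+c_2t)=O(p\Gamma T)$. Choose $\nu$ so that
\[
\nu(c_4-c_2)-2k_1N_1+(k_3+k_4)h_0=0 .
\]
Omit the error in $h_*$ for a moment. The substitution $Z_3=e^{-ik_3h_0t}\mathsf a(t)$, $Z_4=e^{i(\Psi+k_3h_0t)}\mathsf b(t)$ turns the homogeneous system \eqref{pair} into
\[
\mathsf a'=\mp ik_3\gamma\rho_q^\alpha\,\overline{\mathsf b},\qquad \mathsf b'=\mp ik_4\gamma\rho_q^\alpha\,\overline{\mathsf a}.
\]
Hence $\mathsf a''=g^2\mathsf a$, and $|\mathsf a|=D\cosh g(t-T-\tau)$. By the Gronwall argument of Lemma \ref{lin}, the omitted errors contribute at most $C(1+G)\Gamma\tau\,De^{G}=o(De^G)$. Thus $|Z_3|\asymp De^G\approx\rho_q^2$ on $\Sigma_q$. Afterwards there is neither coupling nor source, and $|Z_3|$ is transported.
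\end{proof}

For $q\ge1$, define the converters of level $q$ as the solutions of $(\T_qZ)_{e_j}=0$, $j=5,6,7$, whose values on the line $x=X_{q-1}$ are
\[
Z_5=Z_6=\rho_q^2\,\psi\big((t-t_q)/2w_q\big),\qquad Z_7=\frac{\mathcal P_{q-1}(t)}{\rho_q^6\,Z_3(t,X_{q-1})} .
\]
The division is legitimate by Lemma \ref{gain}. On this line,
\begin{equation}\label{prod}
Z_3\,\overline{Z_5}^{\,2}Z_6Z_7=\mathcal P_{q-1}(t).
\end{equation}
At $t=0$, the wave $Z_j$ is supported near $23(k_j/K_q)^2X_q$, inside $(X_q/10,20X_q)$. Integrating along characteristics as we did for \eqref{phase}, we get $|\D Z_j|\lessapprox a_{e_j}$ for $x\ge X_{q-1}^{1/2}$.

Multiply the signals and converters of level $q$ by $\chi_q$. Let $U^{w}$ be the sum of these waves over all levels, and let $U^{p}=\sum_q(V_q-\rho)$ be the sum of the pumps. Both belong to $\cS^0$.

\subsection{Correction to high order}
We look for $V=\rho+U^p+U^w+U$ with $U\in\cS^c$. At most three levels of pumps are present at any point. So $\rho/2\le V\le2\rho$, and the binomial series of $f^{(k)}(\rho+U^p)$ converges. Its coefficients satisfy
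\[
\sum_\n\big|\D\big(f^{(k)}(\rho+U^p)\big)_\n\big|/\sigma_\n\lessapprox\rho^{\alpha-k}.
\]
Since $|U^w+U|\lessapprox x^{-c}\rho$, we may replace $f(V)$ by its Taylor polynomial at $\rho+U^p$, of a fixed large degree. By \eqref{Phib}, the remainder contributes a negligible term to the equation. So do the modes which are not short, by \eqref{sig}, and so does the residual of $\rho$ on $x\le0$.

With these conventions, the coefficient at $\n$ of $\pa_tV+\pa_x^3V+\pa_xf(V)$ is
\begin{equation}\label{resid}
\begin{aligned}
R_\n={}&-i\Delta_\n V_\n+(\pa_t-3\kappa_\n^2\pa_x)V_\n+i\kappa_\n f(V)_\n\\
&+\big[3i\kappa_\n\pa_x^2V_\n+\pa_x^3V_\n+\pa_xf(V)_\n\big].
\end{aligned}
\end{equation}
By \eqref{sig} and \eqref{beta}, adding an element of $\cS^d$, $d\ge c$, to $V$ has the following effects:
\begin{itemize}
\item the second and third terms change by order $d$;
\item for $\n$ of level $q$, the third term changes by order $d+c$ outside $W_q$;
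\item the bracket changes by order $d+c$.
\end{itemize}

\begin{lemma}\label{wkb}
There is $U\in\cS^c$ such that $\pa_tV+\pa_x^3V+\pa_xf(V)$ is negligible.
\end{lemma}

\begin{proof}
We work modulo the negligible terms produced by the cut-offs $\chi_q$.

Start with $U=0$. Then $R\in\cR^0$, and the zero mode has order $c$. We claim that $R_e$ has order $c$ for every letter $e$ of level $q$. Outside $W_q$ this follows from \eqref{beta}. In $W_q$, expand $f(V)_e$ in words and apply Lemma \ref{words}. The words of type (I) are accounted for by \eqref{phase}, and those of type (II) by $\T_q$. For $e=e_3,-e_4$, those of type (III) contribute
\[
\tfrac i2\kappa_e\big(f^{(5)}(V_q)\big)_{e-e_3}\,Z_3\overline{Z_5}^{\,2}Z_6Z_7,
\]
where the $Z_j$ have level $q+1$. For $X_q^{3/4}\le x\le X_q^2$ these waves solve homogeneous scalar transport equations. Hence
\[
|\pa_x\D Z_j|\lessapprox\big(K_{q+1}^{-2}+\rho^\alpha K_{q+1}^{-1}\big)\rho_{q+1}^2 .
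\]
Integrating from $X_q$ and using \eqref{prod}, we see that their product equals $\mathcal P_q(t)$ up to an error $\lessapprox x^{-1}\rho_{q+1}^{10}$, with all derivatives $\D$. So the contribution is cancelled by \eqref{seed} up to order $c$, and the claim follows.

Now add to $V$ the coefficients $R_\n/(i\Delta_\n)$, for the short modes which are neither zero nor letters. By Lemma \ref{div} this correction lies in $\cS^c$, and the new residual lies in $\cR^c$.

Assume that $R\in\cR^d$ with $d\ge c$. We reach $\cR^{d+c}$ by five successive corrections. The first four lie in $\cS^d$, so they keep $R$ in $\cR^d$. In their effect on the nonlinear term, all products containing two corrections, or one correction and a factor $U$, have order $d+c$. The remaining products are words, to which Lemma \ref{words} applies.

\emph{Step 1.} Add $-\int_0^tR_0\,dt'$ to the zero mode. Then $R_0$ has order $d+c$. The later steps change it only through the bracket in \eqref{resid}, so it keeps this order.

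\emph{Step 2.} At each level, solve $\T_qZ=-R$ for the pumps, and add $\chi_qZ$. By Lemmas \ref{lin} and \ref{words}, the residual of the pumps now has order $d+c$.

\emph{Step 3.} Do the same for the converters and the signals. These corrections do not occur in words of type (I), and their contribution through words of type (II) is contained in $\T_q$. So all letters now have residual of order $d+c$, except for terms of type (III). These affect only signals, and have order $d+c$ outside $W_q$.

\emph{Step 4.} Solve once more for the signals, with the source $-\varpi_qR$. It is supported in $x\ge y=X_q^{3/4}/2$. By Lemma \ref{lin}, the correction of level $q$ is $\lessapprox\max\{x,y\}^{-d}a_e$, with all derivatives $\D$. In $W_{q-1}$ this is $\lessapprox x^{-2d}a_e$. Hence the new terms of type (III) have order $d+c$.

\emph{Step 5.} Add $R_\n/(i\Delta_\n)$ for the remaining short modes. This correction lies in $\cS^{d+c}$.

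We repeat the cycle a fixed number of times. Since $\beta_\n\sigma_\n\le x^{3A}$, \eqref{Phib} shows that the elements of $\cR^d$ are negligible once $d$ is large enough.
\end{proof}

\subsection{Conclusion}
Write $V^\vartheta$ for the function given by Lemma \ref{wkb}. It is smooth, since the sum is locally finite. By (b), $V^\vartheta(0)$ does not depend on $\vartheta$. We set
\[
u_0=\varphi+V^\vartheta(0),
\]
and take $X_0$ so large that $\operatorname{supp}\varphi\subset(-\infty,x_0)$. The lower bound in Theorem \ref{thm} follows from $V^\vartheta\ge\rho/2$.

\emph{Size of $V^\vartheta$.} Since $s+1=1/\alpha$, we have $\rho_q^2K_q^{2s}X_q\le C\ell_q^{10/\alpha}$. The first pump has length $O(\sqrt{p_q}X_q)$, and the second has frequency $p_qK_q$. Hence, uniformly in $t$,
\[
\|V_q-\rho\|_{H^s}^2\le C(\sqrt{p_q}+p_q^{2s})\,\ell_q^{10/\alpha}\le C\ell_q^{-5/\alpha}.
\]
Every other coefficient of level $q$ is $\lessapprox x^{-c}\min\{\rho,\rho_q\}$, with all derivatives $\D$, and its frequency is $\lessapprox K_q$. The part of such a term in a dyadic interval $x\sim y$ has squared $H^s$ norm
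\[
\lessapprox y^{1-2c}\min\{\rho(y),\rho_q\}^2K_q^{2s}\lessapprox y^{-2c}.
\]
The zero mode is $O(\rho)$, with all derivatives. So the series converges in $C([0,1];H^s)$, and its norm tends to zero as $X_0\to\infty$. We fix $X_0$ so that this norm is less than $\delta$.

\emph{The hypotheses of Lemma \ref{stab}.} We estimate the contributions to $V^{\alpha-1}|\pa_xV|$. That of $\rho$ is bounded. That of the second pump is at most $Cp_q\Gamma_q\le1$. Those of $U^w$ and $U$ are $\lessapprox x^{-c}$. That of the first pump is at most $\Gamma_q(\rho_q/\rho)^{1-\alpha}$; it is at most $1$ for $x\le2X_q^{2/3}$, and vanishes for $t\ge24T_q$. By \eqref{Phi},
\[
\pa_t\Phi+C_0V^{\alpha-1}|\pa_xV|\le C .
\]
The conditions on $\pa_x^j\Phi$ are clear. On $[t_0,1]$, with $t_0>0$, the sum in \eqref{Phi} is finite.

\emph{Exact solutions.} Let $\tau_n\downarrow0$, and let $u_n$ be a finite energy solution with $u_n(\tau_n)=\varphi+V^\vartheta(\tau_n)$. On the support of $\varphi$ we have $|\Phi|\le2$. Lemmas \ref{stab} and \ref{wkb} bound $\|e^\Phi(u_n-V^\vartheta)(t)\|_2$ on $[\tau_n,1]$, uniformly in $n$. Since $u_n(\tau_n)\to u_0$ in $H^1$, Lemma \ref{comp} shows that a subsequence of $u_n(\cdot+\tau_n)$ converges to a finite energy solution $u^\vartheta$ with datum $u_0$. By Fatou's lemma,
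\begin{equation}\label{close}
\sup_{0<t\le1}\|e^{\Phi(t)}(u^\vartheta-V^\vartheta)(t)\|_2\le C .
\end{equation}

\emph{The solutions are distinct.} On the segment $\Sigma_q$ we have $\Phi\ge G_q$. So \eqref{close} gives
\[
\|u^\vartheta-V^\vartheta\|_{L^2(\Sigma_q)}\le Ce^{-G_q}\le C\rho_q^4 .
\]
Only modes of nonzero degree contribute to $V^\vartheta-V^{\vartheta'}$. A word for such a mode contains a signal, so $\sigma_\n\le\rho_q^2$ on $\Sigma_q$. Up to an error $\lessapprox X_q^{-c}\rho_q^2$, the difference therefore consists of the signals of level $q$ in $U^w$. Their frequencies $\pm k_3,\pm k_4$ are separated by $\approx K_q$, so an integration by parts against a cut-off shows that they are almost orthogonal. By Lemma \ref{gain}, for $\vartheta\ne\vartheta'$ and all large $q$,
\[
\|V^\vartheta-V^{\vartheta'}\|_{L^2(\Sigma_q)}\ge C^{-1}\ell_q^{-C}\,|e^{i\vartheta}-e^{i\vartheta'}|\,\rho_q^2X_q^{1/2}\ge\rho_q^2 .
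\]
Hence $u^\vartheta(5T_q/2)\ne u^{\vartheta'}(5T_q/2)$ for all large $q$. Since $T_q\to0$, Theorem \ref{thm} is proved. \qed

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

\bibitem{CP} R. Carles and D. Pelinovsky, \emph{On the orbital stability of Gaussian solitary waves in the log-KdV equation}, Nonlinearity 27 (2014), 3185--3202.

\bibitem{CN} T. Cazenave and I. Naumkin, \emph{Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation}, Commun. Contemp. Math. 19 (2017), 1650038.

\bibitem{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CoPa} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

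\bibitem{Da} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{FRRSY} I. Friedman, O. Ria\~no, S. Roudenko, D. Son and K. Yang, \emph{Well-posedness and dynamics of solutions to the generalized KdV with low power nonlinearity}, Nonlinearity 36 (2023), 584--635.

\bibitem{GMPR} N. Gismondi, K. Ma, M. Pathak and A. F. Radu, \emph{Non-unique solutions to the periodic gKdV equation}, arXiv:2606.06916.

\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Resonant one dimensional nonlinear geometric optics}, J. Funct. Anal. 114 (1993), 106--231.

\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983), 93--128.

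\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993), 527--620.

\bibitem{LMP} F. Linares, H. Miyazaki and G. Ponce, \emph{On a class of solutions to the generalized KdV type equation}, Commun. Contemp. Math. 21 (2019), 1850056.

\bibitem{Sch} H. Schamel, \emph{A modified Korteweg--de Vries equation for ion acoustic waves due to resonant electrons}, J. Plasma Phys. 9 (1973), 377--387.

\bibitem{Vi} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Part I}, arXiv:1805.09426.

\end{thebibliography}
\end{document}
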